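\documentclass{amsart}
\usepackage{amssymb, enumerate}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand\cA{\mathcal{A}} \newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}} \newcommand\cL{\mathcal{L}}
\newcommand\cO{\mathcal{O}} \newcommand\cP{\mathcal{P}}
\newcommand\cX{\mathcal{X}} \newcommand\cY{\mathcal{Y}}
\newcommand\CC{\mathbb{C}} \newcommand\HH{\mathbb{H}}
\newcommand\PP{\mathbb{P}} \newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}} \newcommand\ZZ{\mathbb{Z}}
\newcommand\ext{{\textstyle\bigwedge}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title[Hodge numbers of submotives]{Hodge numbers of submotives of hypersurfaces and cyclic covers}
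\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every large submotive of the middle cohomology of a smooth hypersurface of high degree has Hodge numbers nearly proportional to those of the hypersurface, provided there is good reduction at a suitable unramified prime. The same holds, character by character, for cyclic covers. The proof is an ergodic theorem for the action of Frobenius on the cohomology of parabolic sheaves of logarithmic forms.
\end{abstract}

\maketitle

\section{Introduction}

Parabolic bundles were related to orbifolds by Biswas (\cite{biswas}). Borne and Vistoli identified parabolic sheaves on a logarithmic scheme with sheaves on its root stacks, and proposed to study the scheme through these stacks (\cite{BV}). The first case is that of a smooth divisor $D$ of degree $d$ in a smooth projective variety $Y$ of dimension $n$. Here the logarithmic de Rham complex, twisted by parabolic line bundles of finite order, computes the cohomology of $D$ and of the cyclic covers of $Y$ branched along $D$ (\cite{EV}). Its Hodge filtration was described by Griffiths and Green (\cite{griffiths}, \cite{green}). As $d$ grows, the middle Betti number has order $d^{n}$ and the Hodge numbers approach fixed proportions: $1:4:1$ for surfaces in $\PP^{3}$, $1:11:11:1$ for threefolds in $\PP^{4}$, and $1:6:1$ for double planes.

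For special $D$ this cohomology breaks up. For a Fermat hypersurface it has a great many summands, of very different Hodge types (\cite{shioda}). One is led to two questions about an \emph{arbitrary} smooth $D$.

\begin{enumerate}[\upshape (1)]
\item Which Hodge numbers can a submotive have?
\item How much of the cohomology can be algebraic, or supported on divisors?
\end{enumerate}

There are strong results for most members of a family (\cite{MP}, \cite{BBU}), but they say nothing about the special ones. The only restrictions on all members that we know of in the literature are Hodge symmetry and the inequalities given by inclusion. These allow a positive proportion of algebraic classes (see \cite{beauville}). For global Galois representations, Lawrence and Venkatesh make essential use of a restriction on the \emph{mean} Hodge--Tate weight of a subrepresentation (\cite{LV}). We determine the whole distribution of Hodge numbers of a submotive, to first order in $d$, under a hypothesis on the reduction.

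More precisely, let $X\subseteq\PP^{n}$ be a smooth hypersurface of degree $d$ over a number field, with smooth reduction at an unramified prime of residue characteristic $p$. Let $T\subseteq H^{n-1}(X(\CC),\QQ)$ be the image of an algebraic correspondence. Our main result (Theorem~\ref{thm:main}, with Corollary~\ref{cor:motives}) gives, for $a+b=n-1$,
\[
\Bigl|\,h^{a,b}(T)-\frac{\dim T}{b_{n-1}(X)}\,h^{a,b}(X)\Bigr|
\le C\,d^{n}\Bigl(\frac1p+\sqrt{\frac{\log p}{\log d}}\,\Bigr)^{1/n},
\]
where $C$ depends only on $n$. The right-hand side is $o(d^{n})$ when $p\to\infty$ and $p=d^{o(1)}$. In this range, for instance, every submotive of a surface in $\PP^{3}$ has rank $6h^{2,0}+o(d^{3})$, and in every dimension the classes supported on divisors have density zero. The theorem holds for hypersurfaces and cyclic covers of any fixed $Y$, and for all direct summands of the local $p$-adic Galois representation. We do not know how to remove the hypothesis on the reduction, so the questions remain open for arbitrary complex hypersurfaces. The hypothesis is automatic for the covers attached to a tower of root stacks (Example~\ref{ex:tower}).

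The Fermat case shows why one might expect such a result. There the cohomology is indexed by torsion points of a real torus, the Hodge type records the slice of the torus in which a point lies, and Frobenius is multiplication by $p$. A large invariant set is equidistributed by the law of large numbers. In general there is no torus. We replace translations by multiplication by polynomials, which the divided Frobenius of \cite{FM}, \cite{kato} and \cite{DI} turns into multiplication by their $p$-th powers.

Three further ideas come from elsewhere. To compare a Jacobian ring with a monomial one we take roots of forms in matrix algebras, following Backelin, Herzog and Ulrich (\cite{BH}, \cite{HUB}). The subspaces of Definition~\ref{def:depth} are modelled on Oort's canonical filtration (\cite{oort}), though they depend on the lifting to characteristic zero. The estimate that we prove for them is patterned on the inequality of Lasota and Yorke (\cite{LY}).

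\subsection*{Description of contents} Section~\ref{sec:prelim} fixes the setting. In Section~\ref{sec:jacobian} we estimate the growth of a subspace of a Jacobian module under multiplication. Section~\ref{sec:frobenius} introduces Frobenius, and proves an inequality for the Hodge numbers of an arbitrary subrepresentation (Proposition~\ref{prop:ergodic}). The main theorem is deduced from it in Section~\ref{sec:main}.

\section{Definitions and preliminary results}\label{sec:prelim}

\subsection{Conventions}\label{subsec:conventions}
Fix an integer $\nu\ge1$, a noetherian domain $\Lambda$, and a smooth closed subscheme $\mathbf{Y}\subseteq\PP^{M}_{\Lambda}$ with geometrically connected fibers of dimension $n\ge2$ and degree $r$. We assume that the modules $H^{b}(\mathbf{Y},\Omega^{a}_{\mathbf{Y}/\Lambda})$ are free. One example is $\PP^{n}_{\ZZ}$, and every smooth projective variety over a number field has such a model. \emph{All constants, including those implied by $O(\cdot)$, depend only on $\mathbf{Y}\subseteq\PP^{M}_{\Lambda}$ and $\nu$.}

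Let $k$ be an algebraically closed field of characteristic $p\nmid\nu$, let $W$ be its ring of Witt vectors, and put $K=W[1/p]$. Let $\cY$ be the base change of $\mathbf{Y}$ by a homomorphism $\Lambda\to W$. Let $d\ge2$ be a multiple of $\nu$, and let $f\in H^{0}(\cY,\cO(d))$ define a divisor $\cD$ that is smooth over $W$. There are two cases.

\begin{enumerate}[\upshape (a)]
\item If $\nu=1$, we put $\cX=\cD$, $N=n-1$ and $\kappa=1$.
\item If $\nu\ge2$, we let $\pi\colon\cX\to\cY$ be the cyclic cover $z^{\nu}=f$, and put $N=n$ and $\kappa=0$.
\end{enumerate}

Thus $\cX$ is smooth of relative dimension $N$. The special fibers are written $Y$, $D$, $X$. We put $S=k[x_{0},\dots,x_{M}]$. If $q$ is a power of $p$ dividing $j$, then $S^{[q]}_{j}\subseteq S_{j}$ is the space of forms of degree $j$ that are $q$-th powers.

Until Section~\ref{sec:main} we assume that $p$ and $d$ exceed a suitable constant. The letter $j$ always denotes an integer with
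\[
0\le j\le d/2\nu .
\]

\subsection{Parabolic sheaves of logarithmic forms}
The set of \emph{weights} is $\cA=\{1\}$ if $\nu=1$, and $\cA=\{1/\nu,\dots,(\nu-1)/\nu\}$ otherwise. For $\alpha\in\cA$ set
\[
\Omega^{a}_{\alpha}=\Omega^{a}_{Y}(\log D)\otimes\cO(-\alpha d).
\]
These sheaves come from the root stack $\sqrt[\nu]{(Y,D)}$. If $D'$ is its tautological divisor, the line bundle $\cL=\cO(D')\otimes\cO(-d/\nu)$ has trivial $\nu$-th power, and $\Omega^{a}_{\alpha}$ is the component of index $-1/\nu$ of the parabolic sheaf that \cite[Theorem~6.1]{BV} attaches to $\Omega^{a}(\log D')\otimes\cL^{\alpha\nu}$. We need only the following two facts (\cite[2.3 and 3.16]{EV}). For $\nu=1$ there is an exact sequence
\begin{equation}\label{eq:divisor}
0\to\Omega^{a}_{1}\to\Omega^{a}_{Y}\to\Omega^{a}_{X}\to0 .
\end{equation}
For $\nu\ge2$ there is a decomposition into eigensheaves for $\mu_{\nu}$,
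\begin{equation}\label{eq:cover}
\pi_{*}\Omega^{a}_{X}=\Omega^{a}_{Y}\oplus\bigoplus_{\alpha\in\cA}\Omega^{a}_{\alpha}.
\end{equation}
In the second case we use \eqref{eq:cover} to identify weights with nontrivial characters of $\mu_{\nu}$, and a subscript $\alpha$ on a vector space denotes the corresponding eigenspace. In the first case the subscript has no effect.

\begin{definition}
For $0\le a\le N$ and $\alpha\in\cA$ we set
\[
E^{a,\alpha}_{j}=H^{N-a}\bigl(X,\Omega^{a}_{X}(j)\bigr)_{\alpha},\qquad E_{j}=\bigoplus_{a,\alpha}E^{a,\alpha}_{j}.
\]
If $p$ divides $j$, then $\cO(j)$ has a canonical connection, for which $p$-th powers are horizontal, and we set
\[
H_{j}=\bigoplus_{\alpha\in\cA}\HH^{N}\bigl(X,\Omega^{\bullet}_{X}(j)\bigr)_{\alpha}.
\]
If $U\subseteq H_{j}$ is stable under $\mu_{\nu}$, then $\gr^{a,\alpha}U$ denotes the $a$-th graded piece of the filtration induced on $U_{\alpha}$ by the Hodge filtration, and $\gr U$ is the sum of these pieces.
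\end{definition}

Any form acts by multiplication between the spaces $E_{j}$, while only $p$-th powers act between the spaces $H_{j}$.

\subsection{The limiting distribution}\label{subsec:spline}
Let
\[
\beta(x)=\frac1{n!}\sum_{i=0}^{n+1}(-1)^{i}\binom{n+1}{i}\max(x-i,0)^{n}
\]
be the density of a sum of $n+1$ independent uniform variables on $[0,1]$. It is Lipschitz, it is positive exactly on $(0,n+1)$, and $\beta(x)=\beta(n+1-x)$. On $[0,1]$ the functions $\beta(x),\dots,\beta(x+n)$ have sum $1$, and form a basis of the polynomials of degree at most $n$ (\cite[Chapter~IX]{deboor}). Given a weight $\alpha$, we write
\[
P_{a}(t)=\beta(a+\alpha-t)\qquad\text{for }0\le t\le1/2\nu .
\]
Then $P_{0},\dots,P_{n}$ is again such a basis, and $P_{a}(0)>0$ for $a\le N$. If $\nu=1$ we have $P_{n}(t)=t^{n}/n!$. So in both cases
\begin{equation}\label{eq:sum}
\sum_{a=0}^{N}P_{a}(t)=1-\kappa\,t^{n}/n!\,.
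\end{equation}

\section{Jacobian modules}\label{sec:jacobian}

\subsection{The Koszul complex}
We recall the construction of \cite{griffiths} and \cite{green}. Let $\cP$ be the sheaf of first order jets of sections of $\cO_{Y}(d)$, tensored with $\cO(-d)$. It is an extension of $\cO_{Y}$ by $\Omega^{1}_{Y}$, so $\ext^{i}\cP$ is an extension of $\Omega^{i-1}_{Y}$ by $\Omega^{i}_{Y}$, and $\ext^{n+1}\cP=\omega_{Y}$.

By Serre's vanishing theorem on $\mathbf{Y}$ and duality, there is a constant $e_{0}$ such that $H^{b}(\ext^{i}\cP(e))$ vanishes for $b>0$, $e\ge e_{0}$, and for $b<n$, $e\le-e_{0}$. The groups with $|e|<e_{0}$ have dimension $O(1)$, and
\begin{equation}\label{eq:hilbert}
h^{0}\bigl(\ext^{i}\cP(e)\bigr)=\binom{n+1}{i}\frac{r\max(e,0)^{n}}{n!}+O(1+|e|^{n-1}).
\end{equation}

The jet of $f$ is a section $\xi$ of $\cP(d)$, which vanishes nowhere because $D$ is smooth. Hence the Koszul complex
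\begin{equation}\label{eq:koszul}
0\to\cO\to\cP(d)\to\ext^{2}\cP(2d)\to\dots\to\omega_{Y}\bigl((n+1)d\bigr)\to0
\end{equation}
is exact. Sending the jet of $g$ to $f\cdot\mathrm{d}(g/f)$ identifies $\cP/\cO(-d)$ with $\Omega^{1}_{Y}(\log D)$. So \eqref{eq:koszul} breaks into two resolutions
\begin{gather}
0\to\cO(-ad)\to\dots\to\ext^{a-1}\cP(-d)\to\ext^{a}\cP\to\Omega^{a}_{Y}(\log D)\to0,\label{eq:left}\\
0\to\Omega^{a}_{Y}(\log D)\to\ext^{a+1}\cP(d)\to\dots\to\omega_{Y}\bigl((n+1-a)d\bigr)\to0.\label{eq:right}
\end{gather}

\begin{definition}
The \emph{Jacobian module} is the graded $S$-module $J$ with
\[
J_{e}=H^{0}\bigl(\omega_{Y}(e)\bigr)\big/\,\xi\wedge H^{0}\bigl(\ext^{n}\cP(e-d)\bigr).
\]
\end{definition}

\begin{proposition}\label{prop:jacobian}\hfil
\begin{enumerate}[\upshape (a)]
\item For $0\le e\le(n+2)d$ we have $\dim J_{e}=rd^{n}\beta(e/d)+O(d^{n-1})$. Within this range of degrees, multiplication by a form of degree $u\ge1$ that is not zero on $Y$ has kernel and cokernel of dimension $O(ud^{n-1})$.
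\item $H^{b}(Y,\Omega^{a}_{\alpha}(j))=0$ for $a+b<n$.
\item There are maps
\[
J_{(n+1-a-\alpha)d+j}\longrightarrow H^{n-a}\bigl(Y,\Omega^{a}_{\alpha}(j)\bigr)\longleftarrow E^{a,\alpha}_{j}
\]
commuting with multiplication by forms, whose kernels and cokernels have dimension $O(1+\kappa j^{n})$.
\end{enumerate}
\end{proposition}

\begin{proof}
Twist \eqref{eq:koszul} so that its last term is $\omega_{Y}(e)$, and take global sections. The cohomology in the last place is $J_{e}$. In the other places it is bounded by the groups $H^{b}$ of the terms with $0<b<n$, which have dimension $O(1)$. The formula in (a) now follows from \eqref{eq:hilbert}. The cokernel of multiplication has dimension at most $h^{0}(\omega_{Y}(e+u))-h^{0}(\omega_{Y}(e))=O(ud^{n-1})$. The estimate for the kernel follows, since $\beta$ is Lipschitz.

For (b), twist \eqref{eq:left} by $j-\alpha d$. All the twists are then at most $-d/2\nu\le-e_{0}$, so the terms of the resolution have cohomology only in degree $n$.

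For (c), twist \eqref{eq:right} by $j-\alpha d$. Now all the twists are nonnegative, so the higher cohomology of the terms has dimension $O(1)$. The first map is the edge map of the resulting spectral sequence. (When $a=n$, note that $H^{0}(\ext^{n}\cP(j-\alpha d))=0$.) If $\nu\ge2$, the second map is the identity, by \eqref{eq:cover}. If $\nu=1$, it is the coboundary of \eqref{eq:divisor}, and all cohomology groups of $\Omega^{a}_{Y}(j)$ have dimension $O(1+j^{n})$.
\end{proof}

\begin{corollary}\label{cor:hodge}\hfil
\begin{enumerate}[\upshape (a)]
\item We have $\dim E^{a,\alpha}_{j}=rd^{n}P_{a}(j/d)+O(d^{n-1}+\kappa j^{n})$. If $g\in S_{j}$ is not zero on $Y$, the kernel of $g\colon E_{0}\to E_{j}$ has dimension $O(jd^{n-1})$.
\item If $a+b=N-1$, then $\dim H^{b}(X,\Omega^{a}_{X}(j))_{\alpha}=O(1+\kappa j^{n})$.
\item The Hodge and de Rham cohomology modules of $\cX/W$ are free, and the Hodge spectral sequences of $\cX$ and $X$ degenerate. In particular $\gr H_{0}=E_{0}$.
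\end{enumerate}
\end{corollary}

\begin{proof}
Parts (a) and (b) follow from the Proposition, together with \eqref{eq:divisor} and \eqref{eq:cover}. Proposition~\ref{prop:jacobian}(b) holds, with the same proof, on the generic fiber. So for $a+b<N$ both fibers of $\cX$ have the Hodge numbers of $\cY$. By duality the two fibers have equal Hodge numbers for $a+b>N$, and by invariance of Euler characteristics also for $a+b=N$. Hence the Hodge cohomology of $\cX$ is free. The spectral sequence degenerates over $K$, hence over $W$, and the rest follows.
\end{proof}

\subsection{Growth of subspaces}
The next result says that the proportion of $J$ occupied by a submodule cannot drop appreciably as the degree rises. For complete intersections it is an averaged form of the inequality predicted by Eisenbud, Green and Harris (\cite{EGH}).

\begin{proposition}\label{prop:growth}
Suppose that $1/2\nu\le e/d\le n+1-1/2\nu$. For every subspace $G\subseteq J_{e}$,
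\[
\dim S_{j}G\ \ge\ \frac{\beta((e+j)/d)}{\beta(e/d)}\dim G-O(d^{n-1}).
\]
\end{proposition}

\begin{proof}
We need a lemma from \cite{BH}, whose proof we recall.

\begin{lemma}
If $g$ is a form of degree $\delta$ prime to $p$, there is a square matrix $A$ of linear forms with $A^{\delta}=g\cdot\mathrm{id}$.
\end{lemma}

\begin{proof}
For a product of linear forms, use a cyclic permutation matrix having the factors as its nonzero entries. Suppose that $A$ and $A'$ solve the problem for $g$ and $g'$. Let $\zeta$ be a primitive $\delta$-th root of unity, and choose constant matrices with $Z^{\delta}=Z'^{\delta}=1$ and $ZZ'=\zeta Z'Z$. Then $Z\otimes A\otimes1+Z'\otimes1\otimes A'$ solves it for $g+g'$, because the intermediate Gaussian binomial coefficients vanish at $\zeta$.
\end{proof}

Choose $c=O(1)$ so that $\cP^{\vee}(c)$ is globally generated and $\delta=d+c$ is prime to $p$. Contracting $\xi$ with sections of $\cP^{\vee}(c)$ gives a base point free system of sections of $\cO_{Y}(\delta)$, and these annihilate $J$. As $d$ is large, they come from $S$. So there are forms $g_{0},\dots,g_{n}\in S_{\delta}$ that annihilate $J$ and have no common zero on $Y$. Applying the Lemma on separate tensor factors, we get \emph{commuting} matrices of linear forms $A_{0},\dots,A_{n}$, of some size $m$, with $A_{i}^{\delta}=g_{i}$.

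Let $\Gamma=\bigoplus_{e}H^{0}(\omega_{Y}(e))$, and let $R=k[y_{0},\dots,y_{n}]$ act on $\Gamma^{m}$ through the $A_{i}$. This module is finitely generated, since $\Gamma$ is finite over $k[g_{0},\dots,g_{n}]$. It has rank $mr$ by \eqref{eq:hilbert}. Its local cohomology with respect to $R_{+}$ can be computed with the $g_{i}$, so it is the same as with respect to $S_{+}$, and vanishes in degrees $\ge e_{0}$. Thus $\Gamma^{m}$ is generated over $R$ in degrees at most $e_{1}=e_{0}+n+1$.

Choose $mr$ elements of degree $e_{1}$ that are independent over $R$. They give an injection $R(-e_{1})^{mr}\to\Gamma^{m}$, and hence a map
\[
\iota\colon\overline{R}(-e_{1})^{mr}\longrightarrow J^{m},\qquad\text{where }\overline{R}=R/(y_{0}^{\delta},\dots,y_{n}^{\delta}).
\]
By \eqref{eq:hilbert}, its cokernel has dimension $O(md^{n-1})$ in each degree $i\le(n+2)d$. So does its kernel, by Proposition~\ref{prop:jacobian}(a), because $\dim\overline{R}_{i}=d^{n}\beta(i/d)+O(d^{n-1})$.

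Now every subspace $G'$ of degree $i$ in $\overline{R}^{mr}$ satisfies
\begin{equation}\label{eq:matching}
\dim R_{j}G'\ \ge\ \frac{\dim\overline{R}_{i+j}}{\dim\overline{R}_{i}}\,\dim G'.
\end{equation}
Indeed, passing to leading terms reduces this to the case of a set of monomials in $\overline{R}$. That case is the normalized matching property of a product of chains (\cite[Chapter~4]{anderson}): the multiples of a set of monomials occupy at least as large a proportion of each higher degree as the set does of its own degree.

Apply \eqref{eq:matching} to $G'=\iota^{-1}(G^{m})$, which has dimension at least $m\dim G-O(md^{n-1})$. The entries of the $A_{i}$ lie in $S_{1}$, so $\iota(R_{j}G')\subseteq(S_{j}G)^{m}$. Since $\beta(e/d)$ is bounded below, dividing by $m$ gives the result.
\end{proof}

We shall be able to multiply only by $q$-th powers. This costs little when $q$ is small compared with $d$.

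\begin{proposition}\label{prop:powers}
Let $q$ be a power of $p$ dividing $j$. For every subspace $G\subseteq E^{a,\alpha}_{0}$,
\[
\dim S^{[q]}_{j}G\ \ge\ \frac{P_{a}(j/d)}{P_{a}(0)}\dim G-O(q^{M+1}d^{n-1}+\kappa j^{n}).
\]
\end{proposition}

\begin{proof}
Put $e=(n+1-a-\alpha)d$, $B=S^{[q]}_{j}$ and $\gamma=P_{a}(j/d)/P_{a}(0)$. For a subspace $G$ of a graded piece of $J$, put
\[
\Delta(G)=\gamma\dim G-\dim BG .
\]
By Proposition~\ref{prop:jacobian}(c), it suffices to show that the maximum $\Delta_{0}$ of $\Delta$ on subspaces of $J_{e}$ is $O(q^{M+1}d^{n-1})$. Let $u=(M+1)q$. We may assume $u\le d/2\nu$, as otherwise this is trivial. Let $\Delta_{1}$ be the maximum of $\Delta$ on subspaces of $J_{e+u}$.

Let $g$ be a monomial of degree $u$ that is not zero on $Y$. By Proposition~\ref{prop:jacobian}(a), taking an image or an inverse image under $g$ lowers $\Delta$ by at most $O(ud^{n-1})$. Therefore $|\Delta_{0}-\Delta_{1}|=O(ud^{n-1})$. Moreover, if $G$ attains $\Delta_{0}$, then $\Delta_{1}-\Delta(gG)=O(ud^{n-1})$.

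For subspaces $G_{1}$, $G_{2}$ of $J_{e+u}$ we have $B(G_{1}\cap G_{2})\subseteq BG_{1}\cap BG_{2}$, and so
\[
\Delta(G_{1}+G_{2})+\Delta(G_{1}\cap G_{2})\ge\Delta(G_{1})+\Delta(G_{2}).
\]
It follows that $\Delta_{1}-\Delta$ is subadditive. Since $S_{u}G$ is the sum of $O(u^{M})$ subspaces $gG$, we obtain
\[
\Delta_{0}\le\Delta(S_{u}G)+O(u^{M+1}d^{n-1}).
\]
Finally, every monomial of degree $j+u$ is divisible by a monomial in $B$. Hence $BS_{u}G=S_{j}S_{u}G$, and Proposition~\ref{prop:growth}, applied in degree $e+u$, gives $\Delta(S_{u}G)\le O(ud^{n-1})$.
\end{proof}

\section{The action of Frobenius}\label{sec:frobenius}

\subsection{Divided Frobenius}
Put $\mathbf{V}=H^{N}_{\text{\'et}}(\cX_{\overline{K}},\QQ_{p})$. By a \emph{subrepresentation} of $\mathbf{V}$ we mean a subspace stable under both $\Gal(\overline{K}/K)$ and $\mu_{\nu}$.

We use the following facts (\cite{FM}, \cite{faltings}, \cite{fontaine}). The representation $\mathbf{V}$ is crystalline, and $D_{\mathrm{cris}}(\mathbf{V})$ is $H^{N}_{\mathrm{dR}}(\cX_{K})$, with its Hodge filtration and its crystalline Frobenius $\Phi$. For a subrepresentation $V$, the subspace $D_{\mathrm{cris}}(V)$ is stable under $\Phi$ and carries the induced filtration. The valuation of the determinant of $\Phi$ on it equals the sum of the jumps of this filtration. We define
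\[
h^{a,\alpha}(V)=\dim_{K}\gr^{a}D_{\mathrm{cris}}(V)_{\alpha},\qquad b^{\alpha}(V)=\sum_{a}h^{a,\alpha}(V).
\]
For $\nu=1$ these are the Hodge--Tate multiplicities and the dimension of $V$.

\begin{proposition}\label{prop:frobenius}
For $pj\le d/2\nu$ there are $p$-linear maps $\varphi\colon E_{j}\to H_{pj}$, commuting with $\mu_{\nu}$, with the following properties.
\begin{enumerate}[\upshape (a)]
\item $\varphi(gx)=g^{p}\varphi(x)$ for every form $g$.
\item $\varphi\colon E_{0}\to H_{0}$ is bijective.
\item For each subrepresentation $V$ there is a $\mu_{\nu}$-stable subspace $\overline{V}\subseteq H_{0}$ with $\varphi(\gr\overline{V})=\overline{V}$ and $\dim\gr^{a,\alpha}\overline{V}=h^{a,\alpha}(V)$.
\end{enumerate}
\end{proposition}

Being $p$-linear, $\varphi$ carries the part of weight $\alpha$ into the part of weight $p\alpha$ modulo $\ZZ$.

\begin{proof}
This is the theory of \cite{FL}, \cite{FM} and \cite{kato}; we go through the construction in order to check (a). Embed $\cX$ equivariantly in a projective space $\PP$ over $W$ on which $\mu_{\nu}$ acts diagonally. Let $\cC$ be the de Rham complex of the completed divided power envelope of $\cX$ in $\PP$. Filter it by $F^{a}\cC^{i}=I^{[a-i]}\otimes\Omega^{i}_{\PP}$, where $I$ is the ideal of $\cX$. The complex and its graded pieces have no $p$-torsion. The map $\cC\to\Omega^{\bullet}_{\cX}$ is a filtered quasi-isomorphism modulo every power of $p$ (\cite[Theorem~7.2]{BO}).

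Raising the coordinates of $\PP$ to the $p$-th power gives an endomorphism $\Phi$ of $\cC$ that commutes with $\mu_{\nu}$ and induces the crystalline Frobenius. For $a<p$ we have $\Phi(F^{a}\cC)\subseteq p^{a}\cC$. As $p>N+1$, the maps $\Phi/p^{a}$ induce
\[
\gr^{a}\cC/p\longrightarrow\cC/p\qquad(0\le a\le N).
\]
The source is a complex of $\cO_{X}$-modules. So is the target, if a function acts through the $p$-th power of a lifting to $\PP$; this is well defined because $g^{p}=p!\,g^{[p]}$ for $g\in I$. Since $\Phi(g)\equiv g^{p}$ modulo $p$ for $g\in\cO_{\PP}$, the maps are linear for these structures. So we have morphisms $\Omega^{a}_{X}[-a]\to\mathrm{Fr}_{*}\Omega^{\bullet}_{X}$ in the derived category of $\cO_{X}$-modules, where $\mathrm{Fr}$ is the absolute Frobenius. Tensoring with $\cO(j)$ and taking $\HH^{N}$ defines $\varphi$ and proves (a).

Now let $V$ be a subrepresentation; if $\nu\ge2$, discard its $\mu_{\nu}$-invariant summand. Let $L=D_{\mathrm{cris}}(V)\cap H^{N}_{\mathrm{dR}}(\cX/W)$, and choose a splitting $L=\bigoplus L^{a}$ of the filtration, compatible with $\mu_{\nu}$. Since $L$ is saturated, $\overline{V}=L/pL$ is a subspace of $H_{0}$, and $\Phi(L^{a})\subseteq p^{a}L$. The semilinear endomorphism $\bigoplus\Phi/p^{a}$ of $L$ has determinant of valuation zero, so it is bijective. Its reduction is the composite
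\[
\bigoplus L^{a}/pL^{a}\longrightarrow\gr\overline{V}\stackrel{\varphi}{\longrightarrow}H_{0}.
\]
So the first arrow is injective, hence bijective by dimension, and $\varphi(\gr\overline{V})=\overline{V}$. This proves (c), and the case $V=\mathbf{V}$ gives (b).
\end{proof}

\subsection{Almost invariant subspaces}
Let $U\subseteq H_{0}$ be stable under $\mu_{\nu}$, and let $B\subseteq S^{[p]}_{j}$ be a subspace. The space $\gr^{a,\alpha}H_{j}$ is a subquotient of $E^{a,\alpha}_{j}$. By Corollary~\ref{cor:hodge}(b), the boundaries by which one divides have dimension $O(1+\kappa j^{n})$. The image of $B\gr^{a,\alpha}U$ in this subquotient lies in $\gr^{a,\alpha}(BU)$. Therefore
\begin{equation}\label{eq:gr}
\dim\gr^{a,\alpha}(BU)\ \ge\ \dim B\gr^{a,\alpha}U-O(1+\kappa j^{n}).
\end{equation}

A subspace $\overline{V}$ may grow enormously under multiplication. We shall compare it with subspaces that hardly grow at all.

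\begin{definition}\label{def:depth}
The subspaces of $H_{0}$ \emph{of depth $0$} are $0$ and $H_{0}$. A subspace is \emph{of depth $i+1$} if it has the form
\[
\varphi\Bigl(\bigoplus_{a,\alpha}\gr^{a,\alpha}U^{(a,\alpha)}\Bigr),
\]
where each $U^{(a,\alpha)}$ is of depth $i$.
\end{definition}

All of these are stable under $\mu_{\nu}$. In the next statement, it is essential that the constant does not depend on the depth.

\begin{proposition}\label{prop:invariant}
There is a constant $C_{0}$ such that, whenever $U$ is of depth $i$ and $q=p^{i+1}$ divides $j$, we have
\[
\dim S^{[q]}_{j}U_{\alpha}\ \le\ \dim U_{\alpha}+C_{0}\,\frac{j}{p}\,d^{n-1}\qquad\text{for all }\alpha\in\cA .
\]
\end{proposition}

\begin{proof}
We may assume $j>0$. Put $j'=j/p$ and $B=S^{[q/p]}_{j'}$, and let $\alpha'$ be the weight with $p\alpha'\equiv\alpha$. Write $U_{\alpha}=\varphi(\bigoplus_{a}G^{a})$ with $G^{a}\subseteq E^{a,\alpha'}_{0}$. By Proposition~\ref{prop:frobenius}(a) we have $S^{[q]}_{j}U_{\alpha}=\varphi(\bigoplus_{a}BG^{a})$. So it suffices to show that
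\begin{equation}\label{eq:piece}
\dim BG^{a}\le\dim G^{a}+\frac{C_{0}}{n+1}\,j'd^{n-1}.
\end{equation}

If $i=0$, then $G^{a}$ is $0$ or $E^{a,\alpha'}_{0}$, and \eqref{eq:piece} holds for large $C_{0}$ by Corollary~\ref{cor:hodge}(a).

If $i>0$, then $G^{a}=\gr^{a,\alpha'}U'$ with $U'$ of depth $i-1$. By induction,
\[
\sum_{b}\dim\gr^{b,\alpha'}(BU')=\dim BU'_{\alpha'}\le\sum_{b}\dim\gr^{b,\alpha'}U'+\frac{C_{0}}{p}\,j'd^{n-1}.
\]
By \eqref{eq:gr}, the term $b=a$ on the left is at least $\dim BG^{a}-O(j'd^{n-1})$. The space $B$ contains a power of a coordinate that is not zero on $Y$. So, by \eqref{eq:gr} and Corollary~\ref{cor:hodge}(a), each other term on the left is at least $\dim\gr^{b,\alpha'}U'-O(j'd^{n-1})$. Hence
\[
\dim BG^{a}\le\dim G^{a}+\Bigl(\frac{C_{0}}{p}+C_{1}\Bigr)j'd^{n-1},
\]
with $C_{1}$ independent of $C_{0}$ and $i$. This implies \eqref{eq:piece} once $p\ge2(n+1)$ and $C_{0}\ge2(n+1)C_{1}$.
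\end{proof}

\subsection{An ergodic inequality}
From now on we write
\[
\eta=\frac1p+\sqrt{\frac{\log p}{\log d}}\,.
\]

\begin{proposition}\label{prop:ergodic}
Let $V\subseteq\mathbf{V}$ be a subrepresentation, $\alpha$ a weight, and $0\le t\le1/2\nu$. Then
\[
\sum_{a=0}^{N}\frac{P_{a}(t)}{P_{a}(0)}\,h^{a,\alpha}(V)\ \le\ b^{\alpha}(V)+O\bigl((\kappa t^{n}+\eta)\,d^{n}\bigr).
\]
\end{proposition}

\begin{proof}
Let $\ell$ be the largest integer with $p^{(2M+2)\ell}\le d$. If $\ell=0$, then $\eta$ is bounded below and there is nothing to prove. So assume $\ell\ge1$; then $\ell^{-1/2}=O(\eta)$ and $p^{(M+1)\ell}/d\le1/p$. Lowering $t$ by at most $1/p$, we may assume that $t=j/d$ with $j$ divisible by $p^{\ell}$.

Let $u$ range over the pairs $(a,\alpha')$ with $0\le a\le N$ and $\alpha'\in\cA$. Put $c_{u}=P_{a}(t)/P_{a}(0)-1$ if $\alpha'=\alpha$, and $c_{u}=0$ otherwise. These numbers are $O(1)$. For a $\mu_{\nu}$-stable subspace $U\subseteq H_{0}$ set
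\[
\Psi(U)=\sum_{u}c_{u}\dim\gr^{u}U .
\]
We have to bound $\Psi(\overline{V})$ from above.

First let $U$ be of depth $i<\ell$, and put $B=S^{[q]}_{j}$ with $q=p^{i+1}$. Proposition~\ref{prop:invariant}, inequality \eqref{eq:gr} and Proposition~\ref{prop:powers} give
\begin{align*}
\dim U_{\alpha}+O(d^{n}/p)&\ge\dim BU_{\alpha}=\sum_{a}\dim\gr^{a,\alpha}(BU)\\
&\ge\sum_{a}\frac{P_{a}(t)}{P_{a}(0)}\dim\gr^{a,\alpha}U-O(q^{M+1}d^{n-1}+\kappa j^{n}).
\end{align*}
Thus there is a number $\epsilon=O((\kappa t^{n}+1/p)d^{n})$ such that
\begin{equation}\label{eq:drift}
\Psi(U)\le\epsilon\qquad\text{for every $U$ of depth less than $\ell$.}
\end{equation}

Next we define decreasing filtrations $(U_{i}^{\lambda})_{\lambda\in\RR}$ of $H_{0}$. Let $U_{0}^{\lambda}$ be $H_{0}$ for $\lambda\le0$ and $0$ for $\lambda>0$, and set
\[
U_{i+1}^{\lambda}=\varphi\Bigl(\bigoplus_{u}\gr^{u}U_{i}^{\lambda-c_{u}}\Bigr).
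\]
Each $U_{i}^{\lambda}$ is of depth $i$. Let $\Sigma_{i}^{u}$ be the multiset of jumps of the filtration $(\gr^{u}U_{i}^{\lambda})_{\lambda}$ of $E^{u}_{0}$. The multiset $\Sigma_{i}$ of jumps of $(U_{i}^{\lambda})_{\lambda}$ is the union of the $\Sigma^{u}_{i}$, and $\Sigma_{i+1}$ is the union of the translates $\Sigma^{u}_{i}+c_{u}$. We think of the jumps as performing a random walk, whose drift is controlled by \eqref{eq:drift}.

Put $w=\sqrt{\ell}$, and consider the convex function
\[
\theta(\lambda)=\frac1w\int_{-w}^{0}\max(\lambda-s,0)\,ds .
\]
It satisfies $\theta(\lambda)\ge\max(\lambda,0)$, $\theta(0)=w/2$, and $\theta(\lambda+c)\le\theta(\lambda)+c\,\theta'(\lambda)+c^{2}/2w$. Since $\dim\gr^{u}U_{i}^{s}$ is the number of $\lambda\in\Sigma^{u}_{i}$ with $\lambda\ge s$, for $i<\ell$ we have
\[
\sum_{u}\sum_{\lambda\in\Sigma^{u}_{i}}c_{u}\,\theta'(\lambda)=\frac1w\int_{-w}^{0}\Psi(U_{i}^{s})\,ds\le\epsilon .
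\]
So the sums $I_{i}=\sum_{\lambda\in\Sigma_{i}}\theta(\lambda)$ satisfy $I_{i+1}\le I_{i}+\epsilon+O(d^{n}/w)$. As $I_{0}=O(wd^{n})$, we obtain
\begin{equation}\label{eq:upper}
I_{\ell}\le\ell\epsilon+O(\sqrt{\ell}\,d^{n}).
\end{equation}

Finally, let $s_{i}$ be the sum of the jumps of the filtration $(\overline{V}\cap U_{i}^{\lambda})_{\lambda}$ of $\overline{V}$. Because $\varphi(\gr\overline{V})=\overline{V}$, the subspaces
\[
\varphi\Bigl(\bigoplus_{u}\gr^{u}\bigl(\overline{V}\cap U_{i}^{\lambda-c_{u}}\bigr)\Bigr)
\]
form a filtration of $\overline{V}$, whose jumps have sum $s_{i}+\Psi(\overline{V})$. They are contained in the subspaces $\overline{V}\cap U_{i+1}^{\lambda}$, so $s_{i+1}\ge s_{i}+\Psi(\overline{V})$. Since $s_{0}=0$, this gives $s_{\ell}\ge\ell\,\Psi(\overline{V})$. On the other hand, $s_{\ell}$ is the sum of a submultiset of $\Sigma_{\ell}$, so $s_{\ell}\le I_{\ell}$. With \eqref{eq:upper} we conclude that $\Psi(\overline{V})\le\epsilon+O(d^{n}/\sqrt{\ell})$.
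\end{proof}

\section{The main theorem}\label{sec:main}

We keep the notation of (\ref{subsec:conventions}), but no longer assume that $p$ and $d$ are large.

\begin{theorem}\label{thm:main}
There is a constant $C$, depending only on $\mathbf{Y}\subseteq\PP^{M}_{\Lambda}$ and $\nu$, with the following property. Suppose that $\mathbf{V}=H^{N}_{\text{\rm\'et}}(\cX_{\overline{K}},\QQ_{p})$ is the direct sum of two subrepresentations $V$ and $V'$. Then for all $0\le a\le N$ and $\alpha\in\cA$,
\[
\Bigl|\,h^{a,\alpha}(V)-\beta(a+\alpha)\,b^{\alpha}(V)\Bigr|\ \le\ C\,d^{n}\Bigl(\frac1p+\sqrt{\frac{\log p}{\log d}}\,\Bigr)^{1/n}.
\]
\end{theorem}

By Corollary~\ref{cor:hodge}, the number $\beta(a+\alpha)$ differs from $h^{a,\alpha}(\mathbf{V})/b^{\alpha}(\mathbf{V})$ by $O(1/d)$.

\begin{proof}
We have $\dim\mathbf{V}=O(d^{n})$, so we may assume that $\eta$ is smaller than any given constant. Then $p$ and $d$ are large, and the preceding sections apply. Fix $\alpha$, and put
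\[
m_{a}=\frac{h^{a,\alpha}(V)}{rd^{n}P_{a}(0)},\qquad m=\frac{b^{\alpha}(V)}{rd^{n}}.
\]
These numbers are $O(1)$. By Corollary~\ref{cor:hodge}(a), the corresponding numbers for $V'$ are $1-m_{a}+O(1/d)$ and $1-m+O(1/d)$. Proposition~\ref{prop:ergodic}, applied to $V$ and to $V'$, gives
\begin{align*}
\sum_{a=0}^{N}m_{a}P_{a}(t)&\le m+O(\kappa t^{n}+\eta),\\
\sum_{a=0}^{N}(1-m_{a})P_{a}(t)&\le1-m+O(\kappa t^{n}+\eta).
\end{align*}
In view of \eqref{eq:sum}, the polynomial $Q=\sum_{a=0}^{N}(m_{a}-m)P_{a}$ therefore satisfies
\[
|Q(t)|=O(\kappa t^{n}+\eta)\qquad\text{for }0\le t\le1/2\nu .
\]

If $\kappa=0$, the coefficients of $Q$ are $O(\eta)$. Since the $P_{a}$ are linearly independent, $m_{a}-m=O(\eta)$.

If $\kappa=1$, then $Q=O(\eta)$ on the interval $[0,\eta^{1/n}]$. After rescaling this interval, we see that the coefficient of $t^{i}$ in $Q$ is $O(\eta^{1-i/n})$, which is $O(\eta^{1/n})$ for $i<n$. By (\ref{subsec:spline}), the polynomials $P_{0},\dots,P_{n-1}$ are linearly independent modulo $t^{n}$. Hence $m_{a}-m=O(\eta^{1/n})$.

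In both cases, multiplying by $rd^{n}P_{a}(0)$ gives the result.
\end{proof}

Now let $F\subseteq\CC$ be a number field, and let $\mathfrak{p}$ be a prime of $F$ that is unramified over $p$. Suppose that $\cY$ and $f$ come from the local ring $\cO_{F,\mathfrak{p}}\subseteq W(\overline{\mathbb{F}}_{p})$, and let $X_{\CC}$ be the resulting complex variety. By a \emph{submotive} we mean a $\mu_{\nu}$-stable subspace $T\subseteq H^{N}(X_{\CC},\QQ)$ that is the image of the cohomology of a smooth projective $\overline{\QQ}$-scheme under an algebraic correspondence.

\begin{corollary}\label{cor:motives}
For every submotive $T$, every $a$ and every $\alpha\in\cA$,
\[
\dim T^{a,N-a}_{\alpha}=\beta(a+\alpha)\dim(T\otimes\CC)_{\alpha}+O(\eta^{1/n}d^{n}).
\]
The implied constant does not depend on $F$.
\end{corollary}

\begin{proof}
The cup product and the Lefschetz decomposition give a polarization of $H^{N}(X_{\CC},\QQ)$. It is invariant under $\mu_{\nu}$, and nondegenerate on $T$. After tensoring with $\QQ_{p}$, it is preserved up to scalars by $\Gal(\overline{K}/K)$. An open subgroup of this group preserves $T\otimes\QQ_{p}$, and so commutes with the orthogonal projector onto it.

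The endomorphisms of $\mathbf{V}$ with finite Galois orbit form a crystalline representation with finite image. Such a representation is unramified (\cite{fontaine}), hence trivial, because the residue field is algebraically closed. So the projector commutes with all of $\Gal(\overline{K}/K)$, and Theorem~\ref{thm:main} applies to $V=T\otimes\QQ_{p}$. The comparison isomorphism is compatible with algebraic correspondences (\cite[Appendix]{tsuji}), so $h^{a,\alpha}(V)=\dim T^{a,N-a}_{\alpha}$.
\end{proof}

\begin{corollary}
The classes in $H^{N}(X_{\CC},\QQ)$ that vanish on a dense Zariski open subset form a subspace of dimension $O(\eta^{1/n}d^{n})$. In particular this bounds the rank of the algebraic classes when $N$ is even, and the dimension of the algebraic part of the middle intermediate Jacobian when $N$ is odd.
\end{corollary}

\begin{proof}
This subspace $T$ is the image of the Gysin map from a resolution of a divisor (\cite[8.2.8]{deligne}), which may be taken over $\overline{\QQ}$. So it is a submotive with $T^{0,N}=0$. Apply Corollary~\ref{cor:motives} with $a=0$, noting that $\beta(\alpha)>0$. When $\nu\ge2$, the $\mu_{\nu}$-invariant part of the cohomology has dimension $O(1)$.
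\end{proof}

\begin{example}
In Theorem~\ref{thm:main}, an error $o(d^{n})$ cannot be expected unless $d$ grows faster than every power of $p$. Let $\cX\subseteq\PP^{n}$ be the Fermat hypersurface of degree $d=p^{s}-1$. Its primitive cohomology is a sum of eigenlines for $\mu_{d}^{n+1}$, indexed by the tuples $(a_{0},\dots,a_{n})$ with $0<a_{i}<d$ and $d\mid\sum a_{i}$. The Hodge type of an eigenline depends only on $\sum a_{i}$ (\cite{shioda}). Any set of tuples stable under multiplication by $p$ defines an idempotent in $\QQ_{p}[\mu_{d}^{n+1}]$, hence a direct summand of $\mathbf{V}$.

Multiplication by $p$ permutes the $s$ digits of each $a_{i}$ cyclically. Take the tuples for which, in each position, the $n+1$ digits are positive with sum $p-1$. All of them have $\sum a_{i}=d$. We get a summand with a single nonzero Hodge number, of dimension $\binom{p-2}{n}^{s}$. For fixed $s$ and large $p$ this is asymptotic to $d^{n}/(n!)^{s}$.
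\end{example}

\begin{example}\label{ex:tower}
Let $X_{1}\subseteq\PP^{n}$ be a smooth hypersurface over a number field, with equation $g=0$, transversal to all the coordinate strata. Give it the logarithmic structure defined by the coordinate hyperplanes. Its $e$-th root stack is $[X_{e}/\mu_{e}^{n}]$, where $X_{e}$ is the smooth hypersurface
\[
g(x_{0}^{e},\dots,x_{n}^{e})=0 .
\]
Outside a fixed finite set of primes, $X_{e}$ has smooth reduction at every prime not dividing $e$. By the prime number theorem, for large $e$ there is a prime $p\nmid e$ between $\log e$ and $3\log e$. So every submotive $T$ of $X_{e}$, whether or not it is stable under $\mu_{e}^{n}$, satisfies
\[
\dim T^{a,n-1-a}=\beta(a+1)\dim T+O\Bigl(e^{n}\Bigl(\frac{\log\log e}{\log e}\Bigr)^{1/2n}\Bigr),
\]
where the constant now depends on $g$. Along this tower the equidistribution of Hodge numbers holds with no further hypothesis.
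\end{example}

\end{document}
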